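\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\RR}{\mathcal R}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}
\newcommand{\aaa}{\mathbf a}
\newcommand{\bbb}{\mathbf b}
\newcommand{\kkk}{\mathbf k}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}

\title{Independence of exponential sums at a single character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in fixed characteristic, an exponential sum that vanishes at one multiplicative character vanishes at a positive proportion of them, unless that character satisfies a short relation with one of its Frobenius conjugates. The theorem applies to sums over arbitrary varieties, and to characters whose order is an arbitrarily small power of the size of the field. We deduce that Gauss sums of monomials in an individual character satisfy no unexpected algebraic relation of bounded degree. We also show that a large class of elliptic curves have rank $d^{o(1)}$ over $\overline{\mathbb F}_p(t^{1/d})$ when $d=p^m-1$ and $m$ is prime.
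\end{abstract}

\maketitle

\section{Introduction}

Let $k=\mathbb F_q$ have characteristic $p$, let $k_m$ be its extension of degree $m$, and write $Q=q^m$. Fix a non-trivial additive character $\psi$ of $k$. Characters of $k$ and $k^\times$ are extended to $k_m$ through the trace and the norm. The Gauss sum of a character $\chi$ of $k_m^\times$ is
$$
G_m(\chi)=-\sum_{t\in k_m^\times}\chi(t)\psi(t).
$$
Let $T_m$ be the group of characters $\chi=(\chi_1,\ldots,\chi_r)$ of $(k_m^\times)^r$, and put $\chi^\aaa=\prod_l\chi_l^{a_l}$ for $\aaa\in\ZZ^r$.

Extending theorems of Deligne and Katz \cite{K88}, Rojas-Le\'on \cite[Theorem 1]{RL} proved the following. For $1\le i\le n$ fix a character $\eta_i$ of $k^\times$, a point $\mathbf t_i\in(k^\times)^r$ and a non-zero $\aaa_i=\mu_i\bbb_i\in\ZZ^r$, where $\bbb_i$ has coprime coordinates and its first non-zero coordinate is positive. Assume that
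\begin{equation}\tag{$*$}
\text{for each $\bbb$, the formal sums }\sum_{\xi^{\mu_i}=\eta_i}[\xi]\text{ with }\bbb_i=\bbb\text{ are linearly independent.}
\end{equation}
Here $\xi$ runs over the characters of all the $k_m^\times$, identified through the norms. Then the points
$$
\Phi_m(\chi)=\bigl(Q^{-1/2}\chi(\mathbf t_i)G_m(\eta_i\chi^{\aaa_i})\bigr)_{1\le i\le n}
$$
become equidistributed in $(S^1)^n$ as $m\to\infty$. From this he determined the monomial relations among Gauss sums that hold for almost all $\chi$. Equidistribution over $T_m$ is now known for very general sums \cite{K12,FFK,Z,BS}.

These results do not say which relations hold at a \emph{given} character. That is what Hasse's problem on Gauss sums asks \cite{Y}, and it is what one needs in order to bound the rank of an elliptic curve in a Kummer extension. An algebraic relation at $\chi$ persists along the Galois orbit of $\chi$, but Deligne's estimates give no equidistribution on orbits with fewer than $\sqrt Q$ elements. A square-root threshold also appears in the work on Jacobi sums in \cite{LZZ,Xi}. For \emph{products} of Gauss sums one can use Stickelberger's theorem instead, as Yamamoto \cite{Y} did. Ulmer \cite{U07} bounded ranks in this way for abelian varieties whose $L$-functions are made of Jacobi sums, and his paper is the closest antecedent of this one. Here we pass the threshold for arbitrary sums and arbitrary relations.

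Let $\RR$ be the $\overline\QQ$-span of the following functions on $\bigsqcup_mT_m$:
\begin{equation}\label{sum}
S(\chi)=\sum_{x\in Y(k_m)}\psi(\phi(x))\,\eta(h(x))\,\chi(g(x)).
\end{equation}
Here $Y$ is a $k$-scheme of finite type, $\eta$ is a character of $k^\times$, and $\phi,h,g$ are morphisms from $Y$ to $\mathbb A^1$, $\mathbb G_m$, $\mathbb G_m^r$. This is a ring. It contains Gauss sums, Jacobi sums, twisted Kloosterman sums and hypergeometric sums.

Call $\chi\in T_m$ \emph{$\varepsilon$-special} if there are $i\ge0$ and $\aaa,\bbb\in\ZZ^r$, with coordinates at most $Q^\varepsilon$ in absolute value, such that
$$
\chi^{\aaa+q^i\bbb}=\mathbf 1\qquad\text{but}\qquad \aaa+q^i\bbb\not\equiv0\pmod{Q-1}.
$$
Some such exceptions are necessary. For example, $G_m(\chi)=\pm\sqrt Q$ when $\chi\neq\mathbf 1$ has order dividing $\sqrt Q+1$.

\begin{theorem}\label{main}
Let $S_1,\ldots,S_s\in\RR$, let $F$ be a number field and let $\varepsilon>0$. There is $c>0$ such that, for each sufficiently large $m$, at least one of the following holds.
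\begin{enumerate}
\item Some non-trivial complex linear combination of the $S_i$ vanishes at $c|T_m|$ or more elements of $T_m$.
\item For every $\chi\in T_m$ that is not $\varepsilon$-special, the $S_i$ are linearly independent as functions on the $\Gal(\overline\QQ/F)$-orbit of $\chi$.
\end{enumerate}
\end{theorem}

If $F$ is large enough, then $\sigma S_i(\chi)=S_i(\sigma\chi)$ for $\sigma\in\Gal(\overline\QQ/F)$. So for $s=1$ the theorem says that \emph{either $S_1$ vanishes on a positive proportion of $T_m$, or all its zeros are special}. The first alternative is the kind of statement that an equidistribution theorem excludes.

\begin{corollary}\label{gauss}
Assume $(*)$, and fix $\varepsilon>0$, a number field $F$ and an integer $\Delta$. If $m$ is large and $\chi\in T_m$ is not $\varepsilon$-special, then no non-zero polynomial over $F$ of degree at most $\Delta$ vanishes at $\Phi_m(\chi)$.
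\end{corollary}

\begin{proof}
Enlarge $F$ to contain $\sqrt q$ and the roots of unity of order $p(q-1)$. Apply the theorem to the monomials of degree at most $\Delta$ in the $\chi(\mathbf t_i)G_m(\eta_i\chi^{\aaa_i})$. If (1) held for infinitely many $m$, normalized polynomials would vanish at a positive proportion of the $\Phi_m(\chi)$. A limit of these would be a non-zero polynomial vanishing on a subset of $(S^1)^n$ of positive measure, which is impossible.
\end{proof}

In one variable the zeros can be described and counted. Let $l(m)$ be the least prime factor of $m$.

\begin{corollary}\label{count}
Let $k=\Fp$, $r=1$, $S\in\RR$ and $\delta>0$. Suppose that $S$ has $o(Q)$ zeros in $T_m$. If $m$ is large, every zero satisfies $\chi^{b(p^j\pm1)}=\mathbf 1$ for some $1\le b\le Q^\delta$ and $0<j<m$. In particular $S$ has at most $Q^{1/l(m)+3\delta}$ zeros in $T_m$.
\end{corollary}

\begin{proof}
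Take $t_0=\lceil4/\delta\rceil$ and $\varepsilon=\delta/4t_0$. Let $\chi$ be a zero, of order $d$. We may assume $d>Q^\delta$. By the theorem there are $|a|,|b|\le Q^\varepsilon$ such that $a+p^ib$ vanishes modulo $d$ but not modulo $Q-1$. Choose $1\le t\le t_0$ with $ti\equiv e\pmod m$ and $|e|\le m/t_0$. Then $(-a)^t\equiv b^tp^e\pmod d$. After clearing denominators both sides have size at most $Q^{\delta/2}$, so they are equal. Thus $a=\pm p^yb$ with $y\in\ZZ$, and $d$ divides $b(p^j\pm1)$, where $j\equiv i-y\pmod m$. If $j\equiv0$, then either $d\mid2b$ or $a+p^ib\equiv0\pmod{Q-1}$, and both are excluded. The count follows from $\gcd(p^j\pm1,Q-1)\le p^{\gcd(j,m)}+1$.
\end{proof}

The exponent $1/l(m)$ is best possible. Let $\xi$ be a character of $\Fp^\times$ of prime order $l$, and let $l\mid m$. Then $G_m(\chi)-G_m(\chi\xi)$ vanishes at the $Q^{1/l}-1$ solutions of $\chi^{p^{m/l}}=\chi\xi$.

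Our second result applies this to $L$-functions for which there is no formula in terms of Gauss sums.

\begin{theorem}\label{ranks}
Let $E/\Fp(t)$ be a non-isotrivial elliptic curve with additive reduction at exactly one of $t=0$ and $t=\infty$, and let $\delta>0$. For large $m$ we have $L(E/k_m(t),\chi,1)\ne0$ for every character $\chi$ of $k_m^\times$ that is not $\delta$-special. Moreover
$$
\operatorname{rank}E\bigl(\overline{\mathbb F}_p(t^{1/d})\bigr)\le d^{\,1/l(m)+\delta},\qquad d=p^m-1.
$$
In particular the rank is $d^{o(1)}$ when $m$ is prime.
\end{theorem}

For even $m$ and odd $p$, the Legendre curve attains the exponent $1/2$ \cite{U14}.

The characteristic is fixed throughout, and the constants are not effective. We prove algebraic independence on small orbits. We do not prove archimedean equidistribution on them.

The proof replaces Stickelberger's sum of digits by a product of Dwork operators, one for each digit of $\chi$. Along a non-special orbit, any two short blocks of digits are independent. We can therefore find a large grid of conjugates of $\chi$ on which one block is prescribed and every other block is constant in some direction. The leading terms of the prescribed blocks turn out to be too independent to be cancelled by the others.

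Several ideas come from elsewhere. Removing blocks of digits by differencing follows Spiegelhofer \cite{Sp}. Proposition \ref{free} is an algebraic counterpart of the Gowers uniformity of automatic sequences \cite{BKM}, and uses cube groups in the manner of Host and Kra \cite{HK}. Formula (\ref{chain}) is a form of the avalanche principle \cite{GS}. The final count is akin to the composition lemma of Chernikov and Hempel \cite{CH}.

Section \ref{dwork} collects facts about Dwork operators. Sections \ref{reduction}--\ref{proof} prove Theorem \ref{main}, and Section \ref{elliptic} proves Theorem \ref{ranks}. We fix $\overline\QQ\subset\overline\QQ_p\subset\mathbf C$, where $\mathbf C$ is a complete algebraically closed valued field with value group $\mathbb R$ and $\ord p=1$. For an operator or vector $A$ we write $\ord A=-\log_p\|A\|$.

\section{Dwork operators and their random products}\label{dwork}

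A \emph{letter} is an element of $\{0,\ldots,q-1\}^r$. A word $W=\kappa_{n-1}\cdots\kappa_0$ has length $|W|=n$ and value $[W]=\sum q^i\kappa_i\in\NN^r$. A word $w$ of length $m$ defines the character $\mathrm{Teich}^{-[w]}\in T_m$, and we write $S(w)$ for the value of $S$ there. Random words have independent uniform letters.

Banach spaces are of countable type over a finite extension $K$ of $\QQ_p$, with norms in $|K|$. Their closed subspaces have orthogonal complements. We use Serre's theory \cite{Se}. A compact endomorphism $A$ has finite-dimensional Riesz spaces for its non-zero eigenvalues. Its trace is the sum of its eigenvalues, is additive in exact sequences, and satisfies $\ord\Tr A\ge\ord A$. A compact map has a Smith normal form. The valuations $e_1(A)\le e_2(A)\le\cdots$ of the diagonal entries tend to infinity, and $e_1+\cdots+e_t=\ord\wedge^tA$.

Let $X$ be a finite set on which the letters act by permutations that generate a transitive group. A \emph{module over $X$} is a Banach space $V=\bigoplus_{x\in X}V_x$ with compact operators $A_\kappa$ of norm at most $1$ such that $A_\kappa V_x\subset V_{\kappa x}$. Put $A_W=A_{\kappa_{n-1}}\cdots A_{\kappa_0}$. Submodules are closed and graded. Modules pull back along equivariant maps $X'\to X$.

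\begin{lemma}\label{trace}
For $S\in\RR$ there are an integer $a\ge0$, finitely many modules $V^i$ over a point, and $p$-adically bounded numbers $c_i(m)$ such that $Q^aS(w)=\sum_ic_i(m)\Tr(A_w|V^i)$ for all $w$ of length $m$.
\end{lemma}

\begin{proof}
Cut $Y$ in (\ref{sum}) into affine pieces, and embed each of them using $g$ and $h$ as the first coordinates. Detect its equations with $\psi$ and decompose affine space into tori. Up to a power of $Q$, this reduces us to $Y=\mathbb G_m^n$, $g=(x_1,\ldots,x_r)$ and $h=x_{r+1}$.

Dwork's splitting function gives a Laurent series $\Theta$, convergent on a polyannulus around the unit torus, such that $\psi(\phi)\eta(h)=\prod_{i<m}\Theta(x^{q^i})$ at Teichm\"uller points. On the series convergent on this polyannulus put $A_\kappa=U_q\circ g^{-\kappa}\Theta$, where $U_q(\sum a_ux^u)=\sum a_{qu}x^u$. These operators are compact, and Dwork's trace formula \cite{Dw,AS} reads $S(w)=(Q-1)^n\Tr A_w$. Finally, multiply the $A_\kappa$ by a power of $q$ to make their norms at most $1$.
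\end{proof}

The function $\ord\wedge^t(A_W|V_x)$ is non-negative and superadditive. Apply Kingman's theorem \cite{Ki} to the irreducible Markov chain on $X$. It shows that $e_t(A_W|V_x)/|W|$ tends almost surely to a constant $\lambda_t(V)\in[0,\infty]$ independent of $x$, whether $W$ grows to the left or to the right. With $x$ uniform, the mean of $\ord\wedge^t(A_W|V_x)$ is at most $(\lambda_1+\cdots+\lambda_t)|W|$. By compactness $\lambda_t(V)\to\infty$. Pull-back and extension of $K$ do not change the $\lambda_t$. We need three more facts.

(a) \emph{If a finite filtration of $V$ has $t$ graded pieces with $\lambda_1\le C$, then $\lambda_1(V)+\cdots+\lambda_t(V)\le tC$.} Indeed, choosing a largest entry in each of these diagonal blocks of $A_W$ gives a triangular $t\times t$ minor.

(b) \emph{For a submodule $V'$ we have $\lambda_1(V)=\min(\lambda_1(V'),\lambda_1(V/V'))$.} The off-diagonal block of $A_W$ is a sum over the factorizations $W=W'\kappa W''$, with terms of norm at most $\|A_{W'}|V'\|\,\|A_{W''}|V/V'\|$. Apply almost sure convergence to the prefixes and to the suffixes of $W$.

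(c) \emph{If $\lambda_1(V)<\infty$, the probability that $Wx=x$ and $A_W|V_x$ has spectral radius zero tends to $0$ as $|W|\to\infty$.} To see this, let $n$ be the multiplicity of $\lambda_1$ and cut $W=W'W''$ into halves. With probability tending to $1$, the $n$-th exterior powers of $A_{W'}$ and $A_{W''}$ have rank one up to an exponentially small relative error. Moreover their products, in both orders, have norm within a factor $p^{o(|W|)}$ of the product of the norms. It follows that $\Tr\wedge^n(A_W|V_x)\ne0$.

Given $C$, call $V$ \emph{negligible} if $\lambda_1(V)>C$, and \emph{relevant} otherwise. Call $v\in V_x$ \emph{slow} if, for some $C'>C$, we have $\ord A_Wv\ge C'|W|$ with probability tending to $1$. Define slow continuous functionals $\varphi$ on $V_x$ in the same way, using $\varphi\circ A_W$.

\begin{lemma}\label{slow}
If the slow vectors are dense in every $V_x$, or if the slow functionals separate the points of every $V_x$, then $V$ is negligible.
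\end{lemma}

\begin{proof}
Suppose that $V$ is relevant. The mean $a(n)$ of $\ord(A_W|V_x)$ for $|W|=n$ lies in $[0,Cn]$, so $a(n)-a(n-2)$ is bounded along an infinite sequence of $n$. For these $n$ write $W=\kappa W'\kappa'$. By Markov's inequality, with probability at least $1/2$ we have $\|A_{W'}|V_{\kappa'x}\|\ll\|A_W|V_x\|$.

The operators $A_\kappa BA_{\kappa'}$ with $B$ bounded form a relatively compact set. So, with the same probability, $A_W|V_x$ rescaled to norm $1$ lies in a fixed compact set of non-zero operators. Under the first hypothesis there is then a fixed finite set of slow vectors, one of which satisfies $\ord A_Wv\le\ord(A_W|V_x)+O(1)$. This contradicts $\lambda_1(V)\le C$. The argument for functionals is the same.
\end{proof}

\section{Reduction to irreducible modules}\label{reduction}

Suppose that Theorem \ref{main} is false. We may assume $\varepsilon<1/4$. There is then an infinite set of $m$ with two properties. First, the largest proportion of $T_m$ on which a non-trivial combination of the $S_i$ vanishes tends to $0$. Second, for each $m$ some non-trivial combination $f$, with algebraic coefficients, vanishes on the orbit of a character $\chi$ that is not $\varepsilon$-special.

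Fix a non-principal ultrafilter on this set. Until the end of Section \ref{proof}, limits in $m$ and assertions about large $m$ refer to it. An object is \emph{fixed} if it does not depend on $m$.

We may assume that the $S_i$ take algebraic integer values, that $a=0$ in Lemma \ref{trace}, and that the least valuation of a coefficient of $f$ is $0$. Enlarge $F$ so that the $S_i$ are $\Gal(\overline\QQ/F)$-equivariant, and so that this group acts on roots of unity through $\{u\in\widehat\ZZ^\times:u\equiv1\bmod N_0\}$ for some $N_0$.

Let $d$ be the order of $\chi$. Let $w(u)$ be the word of $\chi^u$, with value in $[0,Q-2]^r$, and put $\kkk=[w(1)]$. Call an integer $u$ \emph{allowed} if $(u,d)=1$ and $u\equiv1\pmod{N_0}$. Then
\begin{equation}\label{vanish}
f(w(u))=0\quad\text{for all allowed }u.
\end{equation}

Put $D_e=q^e-1$. The \emph{class} of $W$ at level $e$ is $(|W|\bmod e,\ [W]\bmod D_e)$. Under concatenation the classes form a finite group $\Gamma_e$. Let $\Omega_e$ be the monoid of words of trivial class. Levels are ordered by divisibility.

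\begin{lemma}\label{class}
There are a fixed $C$ and fixed compatible classes $\gamma_e\in\Gamma_e$ such that, for each $e$:
\begin{enumerate}
\item a proportion bounded away from $0$ of the words $w$ of length $m$ have class $\gamma_e$ and satisfy $\ord f(w)\le Cm$;
\item the second component of $\gamma_e$ is congruent to $u_e\kkk$ modulo $(D_e,Q-1)$ for some allowed $u_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choosing the characters one at a time shows that $\det(S_i(\chi_j))$ vanishes on a proportion $o(1)$ of $T_m^s$. It is an algebraic integer whose conjugates have size $Q^{O(1)}$. The characters whose words have value congruent to $u\kkk$ modulo $(D_e,Q-1)$, for some allowed $u$, form a Galois-stable set $\mathcal T_e$ of density at least $D_e^{-r}$.

The product of the non-zero determinants over $\mathcal T_e^s$ is a non-zero integer of $F$. Taking its norm shows that their mean valuation is at most $Cm/2$, with $C$ independent of $e$. So at least a third of the tuples have a determinant of valuation at most $Cm$. By Cramer's rule, each such tuple contains a character with $\ord f\le Cm$. Hence some class of level $e$ satisfies (1) and (2). Both properties pass to lower levels, so K\"onig's lemma gives a compatible choice.
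\end{proof}

From now on ``relevant'' refers to this $C$. Let $X_e=\Gamma_e/\langle\gamma_e\rangle$. Its base point $o$ is fixed by the words of class $\gamma_e$.

\begin{proposition}\label{normal}
There are fixed $e$ and $K$, and a non-empty finite family of fixed relevant modules $V_j$ over $X_e$, with the following properties.
\begin{enumerate}
\item For $w$ of length $m$ and class $\gamma_e$,
$$
f(w)=\sum_jc_j\Tr(A_w|V_{j,o})+\mathcal E(w).
$$
Here $c_j\in\mathbf C$ depends only on $m$, and $\mathcal E$ is a combination, with bounded coefficients, of the traces on finitely many fixed negligible modules.
\item Let $x\in X_e$ and let $D$ be prime to $p$. Let $I_j:K^{n_j}\to V_{j,x}$ be injective, and let $P_j:V_{j,x}\to K^{n_j}$ be continuous and surjective. Then there are words $Y\in\Omega_e$, all of the same length and with values divisible by $D$, such that the tuples $(P_jA_YI_j)_j$ span $\bigoplus_jM_{n_j}(K)$.
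\end{enumerate}
\end{proposition}

\begin{proof}
Consider finite filtrations of the modules of Lemma \ref{trace}, after pull-back to some $X_e$ and a finite extension of $K$. By (a) the number of relevant pieces is bounded. Choose data for which it is maximal.

Let $V$ be a relevant piece, and let $V'$ be the closure of the sum of its negligible submodules. By Lemma \ref{slow}, $V'$ is negligible. By (b), every non-zero submodule of $V/V'$ is relevant, and by maximality its quotient is negligible. Lemma \ref{slow} now shows that the intersection of these submodules is non-zero, so it is irreducible. After refining the filtrations, we may therefore assume that the relevant pieces are irreducible.

They stay irreducible over every higher $X_{e'}$ and every finite Galois extension of $K$. Indeed, by maximality a proper non-zero submodule $V'$ there would be negligible or have negligible quotient. In the first case, the Galois conjugates of the $V'_y$, for $y$ above $x$, would span a dense space of slow vectors. In the second case their intersection would be zero, so the slow functionals would separate points. Both contradict Lemma \ref{slow}.

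Additivity of traces gives a formula as in (1). Among all such formulas using some of these relevant pieces, at this or any higher level, choose one with the fewest $V_j$. At least one is needed, by Lemma \ref{class}(1).

To prove (2), we may raise $e$ so that $D\mid D_e$. We may also extend $K$, and multiply the operators $A_\kappa$ on each $V_j$ by a scalar. By (c), some non-empty $W_0\in\Omega_e$ has non-zero spectral radius on every $V_{j,x}$. Rescale so that these radii are $1$. Then $A_{W_0}^{t!}$ converges on $\bigoplus_jV_{j,x}$ to an idempotent $E$ of finite rank. Put
$$
\MM=\bigoplus_j\operatorname{End}(EV_{j,x}),\qquad g=EA_{W_0}E\in\MM^\times,\qquad h=|W_0|.
$$

\emph{Step 1. For every multiple $e'$ of $e$, the $EA_WE$ with $W\in\Omega_{e'}$ span $\MM$.}
Choose a section $\iota:X_{e'}\to\Gamma_{e'}$ with $\iota(o)=1$. For a character $\zeta$ of $\langle\gamma_{e'}\rangle$, twist the pull-back of $V_j$ by multiplying $A_\kappa$ on the component $y$ by $\zeta(\iota(\kappa y)^{-1}\kappa\iota(y))$. Now take $y$ above $x$. A word $W$ fixing $y$ is twisted by $\zeta(\delta(W))$, where $\delta(W)=\iota(y)^{-1}W\iota(y)$.

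On the sum of all the twists, the operators $EA_WE$ with $Wy=y$ span an algebra, since $E$ is a limit of such $A_W$. An invariant subspace of the image of $E$ generates a submodule $Z$, and is recovered from it as $EZ_y$. So this algebra acts absolutely irreducibly on $EV_{j,x}$ for each pair $(j,\zeta)$.

Suppose that two distinct pairs $(i,\zeta)$ and $(j,\zeta')$ gave isomorphic representations. The graph of the isomorphism would generate a submodule whose two projections are injective with dense image. These projections would identify the Riesz spaces, and hence the traces. For $w$ of class $\gamma_{e'}$ we would get, with the rescaled operators,
$$
\zeta(\gamma_{e'})\Tr(A_w|V_{i,o})=\zeta'(\gamma_{e'})\Tr(A_w|V_{j,o}).
$$
Whether or not $i=j$, this removes a term from (1), contrary to minimality.

So the representations are pairwise non-isomorphic, and the algebra is the product of their endomorphism algebras. By Fourier inversion in $\zeta$, the $EA_WE$ with any prescribed $\delta(W)$ span $\MM$. Taking $\delta(W)=1$ proves the claim. The argument remains valid if the $V_j$ are further rescaled by units, which does not change $E$.

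We also record a consequence. If $Wy=y$, write $E$ as a combination of the $EA_{W'}E$ with $\delta(W')=\delta(W)^{-1}$. This shows that $A_WE$ and $EA_W$ lie in the closed span of the $A_Z$ with $Z\in\Omega_{e'}$. By irreducibility, the spaces $A_ZEV_{j,x}$ span a dense subspace of $V_{j,x}$, and the maps $EA_Z$ separate its points. Hence
\begin{equation}\label{span}
\text{the }(P_jA_ZBA_{Z'}I_j)_j\text{ with }Z,Z'\in\Omega_h,\ B\in\MM,\text{ span }\bigoplus_jM_{n_j}(K).
\end{equation}

\emph{Step 2. Words of equal length.}
Give $g^{\pm1}$ weight $\pm1$, and give $EA_WE$ weight $|W|/h$ for $W\in\Omega_h$. Let $\BB$ be the algebra spanned by the products of total weight $0$. We claim that $\BB=\MM$.

The element $g$ normalizes $\BB$, and Step 1 gives $\MM=\sum_{i\in\ZZ}\BB g^{ti}$ for every $t\ge1$. The radical of $\BB$ therefore generates a nilpotent ideal of $\MM$, so $\BB$ is semisimple. Choose $t$ such that $g^t$ fixes the centre of $\BB$. By the Skolem--Noether theorem $g^t=\beta z$, where $\beta\in\BB$ and $z$ commutes with $\BB$. Then $z=(z_j)$ is central in $\MM$, so $\BB$ acts absolutely irreducibly on each $EV_{j,x}$.

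If the actions for $i\ne j$ were isomorphic, $z_i/z_j$ would be a unit, because the eigenvalues of $g$ are units. Rescale $V_j$ by an $ht$-th root of $z_i/z_j$. The $i$-th and $j$-th components of $EA_WE$ would then correspond for all $W\in\Omega_{ht}$, contrary to Step 1. Thus $\BB=\MM$.

In (\ref{span}) we may therefore use finitely many operators of the form
$$
A_Zg^{a_0}A_{W_1}g^{a_1}\cdots A_{W_l}g^{a_l}A_{Z'},\qquad |Z|+|Z'|+\sum|W_i|+h\sum a_i=0.
$$
Inserting empty words, we may take the same $l$ in all of them. Replace each $g^a$ by $A_{W_0}^{a+t!}$. For large $t$ the resulting tuples still span. They come from words in $\Omega_e$ of the common length $(l+1)h\,t!$.
\end{proof}

\section{The group of leading terms}

Write $X=X_e$. Let $n_j$ be the multiplicity of the exponent $\lambda_1(V_j)$, and put $n_*=|X|\sum_jn_j$. Set
$$
\theta=\varepsilon/20r^2,\qquad R=\lceil4/\theta\rceil+1.
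$$
Choose $L\ge2$ so large that
\begin{equation}\label{L}
(1-n_*^{-2})^{L^R}\,(n_*^2RL^R+1)^{n_*^2RL^{R-1}}<1,
\end{equation}
and let $\Lambda=\{1,\ldots,L\}^R$.

Choose $\alpha_j\in\mathbf C$ of valuation $\lambda_1(V_j)$, and let $\tilde A_W$ act on $V_j$ as $\alpha_j^{-|W|}A_W$. Fix a sufficiently small $c_0>0$. The \emph{defect} of $W$ is the least $\Delta\ge0$ such that on every $V_{j,x}$
$$
|e_t(\tilde A_W)|\le\Delta\quad(t\le n_j),\qquad e_{n_j+1}(\tilde A_W)\ge c_0|W|-\Delta,
$$
and such that $\ord A_W\ge(C+c_0)|W|-\Delta$ on the negligible modules occurring in $\mathcal E$. The defect is $o(|W|)$ in probability. We can therefore choose integers $\nu\to\infty$ and $\nu_0$, with $\nu_0=o(\nu)$ and $\nu=o(m)$, such that the following holds uniformly for lengths between $\nu$ and $m$: a random word has defect at most $\nu_0$ with probability $1-o(1)$. Words of such a length and defect are called \emph{typical}.

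A scalar or operator $B$ depending on $m$ is \emph{moderate} if $\lim\ord B/\nu\ge0$. Write $B\approx B'$ if $\lim\ord(B-B')/\nu>0$. The moderate scalars modulo $\approx$ form the residue field $\KK$ of a valuation on an ultrapower of $\mathbf C$. This field is algebraically closed and contains $K$, so it has characteristic $0$.

Write $\KK^{n_*}=\bigoplus_{j,x}\KK^{n_j}$, and call the summands \emph{blocks}. Keeping the first $n_j$ terms of the Smith form of $\tilde A_W$ on each $V_{j,x}$ gives an operator $I_WP_W$, factored through $\mathbf C^{n_*}$ with $I_W$ isometric. We choose this factorization once for each word.

A word $W$, depending on $m$, is \emph{regular} if $\tilde A_W\approx I_WP_W$ and the retained diagonal entries have valuation $o(\nu)$. Typical words are regular. For regular $W,W'$ let $J(W,W')$ be the image of $P_WI_{W'}$ in $M_{n_*}(\KK)$. Since $P_{W'}$ has a moderate right inverse, $WW'$ is regular if and only if $J(W,W')$ is invertible. For a fixed number of regular words,
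\begin{equation}\label{chain}
\tilde A_{W_1\cdots W_t}\approx I_{W_1}J(W_1,W_2)\cdots J(W_{t-1},W_t)P_{W_t}.
\end{equation}

We now choose a typical word $b$ of length $\nu$, and words $U,U'$ of length between $2\nu$ and $4\nu$. Call $W$ \emph{admissible} if $|W|=O(\nu)$ and $W$, $bW$, $Wb$ are regular. For fixed $n\ge0$, $1\le a<q^t$ and $y\in\NN^r$, let $Z_{n,t}(a,y)$ be the word of length $t+|U|+n+|U'|$ and value
$$
a\,[U0^nU']+q^{|U'|}y.
$$
We require the following.
\begin{itemize}
\item[(A)] Every $Z_{n,t}(a,y)$ is admissible. Cutting off its first or its last $\nu$ letters splits it into two regular words, and these letters do not depend on $y$.
\item[(B)] We have $U=U_0\kappa$ and $U'=\kappa'U_0'$ with $U_0,U_0'$ regular. Adjoining these letters increases $\ord\wedge^{n_j}$ by $O(1)$ on every component of every $V_j$.
\item[(C)] For a random word $M$ of length $\lfloor m/(R-1)\rfloor$, both $bM$ and $Mb$ are typical with probability $1-o(1)$.
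\end{itemize}
Take $b,U,U'$ at random. As in Lemma \ref{slow}, the linear bound on the means gives a length in $[2\nu,4\nu]$ for which (B) holds with probability at least $1/2$. The map $(U,U')\mapsto Z_{n,t}(a,y)$ is injective, so this word has bounded density with respect to a uniform word. Hence each of the countably many conditions in (A) holds with probability $1-o(1)$. So does (C), by Markov's inequality. Imposing a number of these conditions that grows slowly with $m$ gives the required choice.

For admissible $W$ put
$$
\rho(W)=J(b,W)J(W,b)\in\mathrm{GL}_{n_*}(\KK).
$$
This is the image of $P_b\tilde A_WI_b$. It permutes the blocks according to a permutation of $X$. By (\ref{chain}), if $W,W'$ are admissible then so is $WbW'$, and $\rho(WbW')=\rho(W)\rho(W')$.

A \emph{configuration} is a family $(W_\omega)_{\omega\in\Lambda}$ of admissible words of equal length with values of the form
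$$
[W_\omega]=z+y_{1,\omega_1}+\cdots+y_{R,\omega_R}.
$$
Configurations are closed under the operation $WbW'$. A closed subsemigroup of an algebraic group is a subgroup. So the Zariski closure $G$ of the $\rho(W)$ is a group, and so is the Zariski closure $H\subset G^\Lambda$ of the images of configurations.

Let $N$ be the set of $g\in G$ such that $H$ contains the tuple equal to $g$ at $(1,\ldots,1)$ and to $1$ elsewhere. Since $H$ contains the diagonal, $N$ is a closed normal subgroup of $G$. By symmetry $N^\Lambda\subset H$.

\begin{proposition}\label{free}
For each $x\in X$ there are elements of $N$ that preserve every block and whose restrictions to the blocks $(j,x)$ span $\bigoplus_jM_{n_j}(\KK)$.
\end{proposition}

\begin{proof}
Put $\Psi_{n,t}(a,y)=\rho(Z_{n,t}(a,y))\,\rho(Z_{n,t}(a,0))^{-1}$.

\emph{Step 1. Spanning.}
If $|Y|=n$, then $Z_{n,t}(1,[Y])=0^tUYU'$. Let $P^\circ_{U_0}$ be $P_{U_0}$ with its diagonal entries replaced by $1$. Put $P=P^\circ_{U_0}A_\kappa$ and $I=A_{\kappa'}I_{U'_0}$. Then
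$$
\rho(0^tUYU')=g\,(P\tilde A_YI)\,g',
$$
where $g,g'$ are independent of $Y$, invertible, and permute the blocks. By compactness of $A_\kappa$ and $A_{\kappa'}$, the maps $P$ and $I$ converge in norm along the ultrafilter. By (B) the limits are surjective and injective respectively.

Apply Proposition \ref{normal}(2) to these limits. A determinant with non-zero limit is non-zero in $\KK$. So for each $x$ and each $D$ prime to $p$ there is an $n$ such that, for any $t\ge1$, certain $\Psi_{n,t}(1,y)$ with $y\in D\NN^r$ preserve every block and span $\bigoplus_jM_{n_j}(\KK)$ at $x$. In particular a subgroup of finite index in $G$ acts irreducibly on each block, so $G$ is reductive. It remains to find $D$ and $t$, independent of $n$, for which these elements lie in $N$.

\emph{Step 2. A nilpotent quotient.}
Let $G_1$ be the closed subgroup generated by the $\rho(W)\rho(W')^{-1}$ with $|W|=|W'|$. It is normal in $G$. It contains $N$, because the coordinates of any element of $H$ agree modulo $G_1$.

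Consider the configuration equal to $W$ where $\omega_i=1$ and to $W'$ elsewhere. It shows that, for $g\in G_1$, the group $H$ contains the tuple equal to $g$ where $\omega_i=1$ and to $1$ elsewhere. An iterated commutator of such tuples, one for each $i$, is supported at $(1,\ldots,1)$. Hence $T=G_1/N$ is nilpotent.

Since $T$ is also reductive, $T^\circ$ is a torus. The action of $T$ on its character lattice is finite and unipotent, so $T^\circ$ is central. Therefore $[T,T]$ is finite, say of order $c_1$, and $T^{\mathrm{ab}}$ is diagonalizable. By rigidity, $G$ acts on $T^{\mathrm{ab}}$ through $G/G^\circ$. Let $e_0=[G:G^\circ]$.

\emph{Step 3. Polynomiality.}
Fix $n$ and $t$ with $q^t>q^{e_0}R$, and drop them from the notation. For $z=(a,y)$ put $\varphi(z)=\rho(Z(z))\rho(Z(1,0))^{-1}\in G_1$. Take a cube with corner $z$ and edges $h_1,\ldots,h_R$ in the domain of $\varphi$. For each $\mathcal S\subset\{1,\ldots,R\}$, the tuple
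$$
\omega\longmapsto\varphi\Bigl(z+\sum_{i\in\mathcal S,\ \omega_i=1}h_i\Bigr)
$$
lies in $H$. Multiply these tuples with exponents $(-1)^{|\mathcal S|}$. Away from $(1,\ldots,1)$ the coordinates of the product lie in $[T,T]$ modulo $N$. So its $c_1$-th power has all coordinates but one in $N$, and then the last one is in $N$ too.

Write $T^{\mathrm{ab}}$ additively. We have shown that the $R$-th differences of $c_1\varphi$ vanish there. Newton's interpolation formula gives
\begin{equation}\label{poly}
R!\,c_1\Psi(a,y)=\sum_{i+|\mathbf v|<R,\ \mathbf v\ne0}a^iy^{\mathbf v}\,t_{i,\mathbf v},\qquad t_{i,\mathbf v}\in T^{\mathrm{ab}}.
\end{equation}

\emph{Step 4. Shifting the digits.}
Let $qa<q^t$ and $Z_y=Z_{n,t-1}(a,y)$. Then $Z(a,y)=0Z_y$ and $Z(qa,qy)=Z_y0$. If $Z^-$ consists of the first $\nu$ letters of $Z_y$, then by (A)
$$
g:=\rho(0Z_y)\rho(Z_y)^{-1}=(P_b\tilde A_0I_{Z^-})(P_bI_{Z^-})^{-1}
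$$
does not depend on $y$. Similarly $\rho(Z_y)^{-1}\rho(Z_y0)$ does not depend on $y$. Hence
\begin{equation}\label{shift}
\Psi(a,y)=g\,\Psi(qa,qy)\,g^{-1}.
\end{equation}
The class of $g$ modulo $G_1$ does not depend on $a$. So $\Psi(q^{e_0}a,q^{e_0}y)=\Psi(a,y)$ in $T^{\mathrm{ab}}$ for $1\le a\le R$.

Substitute this into (\ref{poly}) and use Vandermonde determinants. Each element $(q^{e_0(i+|\mathbf v|)}-1)t_{i,\mathbf v}$ is then killed by a positive integer depending only on $R$ and $r$. Consequently all the $\Psi(a,y)$ lie, modulo $N$, in a finite subgroup $T_0\subset T$ independent of $n$ and $t$.

\emph{Step 5. Periodicity.}
Let $\mathbf v$ be a coordinate vector, and put $s_l=\Psi(a,y+l\mathbf v)N$. Use the configurations
$$
\omega\longmapsto Z\bigl(a,\ y+(l+\#\{i:\omega_i\ne1\})\mathbf v\bigr).
$$
By the definition of $N$, the values $s_{l+1},\ldots,s_{l+R}$ determine $s_l$. Counting the $i$ with $\omega_i=1$ instead shows that $s_l,\ldots,s_{l+R-1}$ determine $s_{l+R}$. So $(s_l)$ is purely periodic, with period dividing $D'=(|T_0|^R)!$. It follows that $\Psi(a,y)\in N$ for $y\in D'\NN^r$.

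Choose $D$ prime to $p$ and $i$ with $D'\mid q^iD$, and take $t>i$. For $y\in D\NN^r$, formula (\ref{shift}) shows that $\Psi(1,y)$ is conjugate in $G$ to $\Psi(q^i,q^iy)$, which lies in $N$.
\end{proof}

\section{Digits along a Galois orbit}

This is the only section that uses the hypothesis that $\chi$ is not special. Arrange the $m$ positions of a word on a circle, and write $D=D_e$.

\begin{lemma}\label{arcs}
Let $\mm\le Q^{\varepsilon/2}$ be a multiple of $D$, and let $u=u_*+\mm v$ with $v$ uniform modulo $Dd$. Take two arcs of length at most $\theta m$, the first containing both ends of the word. Prescribe the letters of $w(u)$ on their union, and prescribe $[w(u)]$ modulo $D$ within the coset $u_*\kkk+(Q-1)(\ZZ/D)^r$. The probability of this event is $1+o(1)$ times its value for independent uniform choices, uniformly in all the data.
\end{lemma}

\begin{proof}
Let $\xi=\kkk/(Q-1)$. The base $q$ expansion of the fractional part of $u\xi$ repeats $w(u)$. So the letters on the two arcs are the leading digits of the fractional parts of $q^iu\xi$ and $q^{i'}u\xi$, for suitable $0\le i,i'<m$. Also
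$$
[w(u)]=u\kkk-(Q-1)\lfloor u\xi\rfloor,\qquad \lfloor u\xi\rfloor=\lfloor q^{m-i}(q^iu\xi)\rfloor-u\kkk.
$$
Here $u\equiv u_*\pmod D$ and $q$ is invertible modulo $D$. It therefore suffices to show that $(q^iu\xi/D,\ q^{i'}u\xi)$ is equidistributed modulo $1$ at the scale of the relevant boxes.

Suppose that the cyclic distance from $i$ to $i'$ exceeds $4r\theta m$. The Weyl sum of frequency $(\aaa,\bbb)$ vanishes unless
$$
\chi^{\mm(q^i\aaa+Dq^{i'}\bbb)}=\mathbf 1.
$$
Let the frequency have size at most $Q^{3r\theta}$. Multiplying by a power of $q$ brings the exponent to the form $\aaa'+q^l\bbb'$ modulo $Q-1$, where $\{\aaa',\bbb'\}=\{\mm\aaa,\mm D\bbb\}$ and $4r\theta m<l\le m/2$. As $\chi$ is not special, this vector is divisible by $Q-1$. Its coordinates are smaller than $Q-1$, so it is zero. Since $q^l>DQ^{3r\theta}$, this forces $\aaa=\bbb=0$. By the Erd\H os--Tur\'an--Koksma inequality the discrepancy is $O(Q^{-3r\theta})$, whereas the boxes have volume $\gg Q^{-2r\theta}$.

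Otherwise both arcs lie in a single arc of length at most $5r\theta m$. Argue in the same way with that arc alone, using frequencies up to $Q^{6r^2\theta}$. The boxes now have volume $\gg Q^{-5r^2\theta}$.
\end{proof}

\begin{proposition}\label{grid}
For every configuration $(W_\omega)$ there are allowed integers $u_\omega$ such that $w(u_\omega)$ has class $\gamma_e$ and
$$
w(u_\omega)=b\,M_{1,\omega}\cdots M_{R-1,\omega}\,b\,W_\omega,
$$
with the following properties. Put $M_{0,\omega}=M_{R,\omega}=b$. Then for $1\le i\le R$ the words $M_{i,\omega}$ and $M_{i-1,\omega}M_{i,\omega}$ are typical, and the pair $(M_{i-1,\omega},M_{i,\omega})$ does not depend on $\omega_i$.
\end{proposition}

\begin{proof}
Divide the positions between the two copies of $b$ into windows $1,\ldots,R-1$ of length $(1+o(1))m/(R-1)$. Give the first and last windows the length occurring in (C). Write $[W_\omega]=z+\sum_iy_{i,\omega_i}$, normalized so that $z$ and the $y_{i,a}$ lie in $\NN^r$. Let $\mm=Q^{o(1)}$ be the product of $DN_0$ and all primes up to $m/\sqrt{\log m}$.

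By Lemma \ref{arcs} there are integers $h_{i,a}\equiv0\pmod\mm$ such that $w(h_{i,a})$ has the following properties. Its value is divisible by $D$, and its last $|W_\omega|$ letters spell $y_{i,a}$. It is zero on both copies of $b$, on window $1$, and on those of the windows $i-1,i,i+1$ that exist.

Choose $u\equiv u_e\pmod\mm$ at random, conditioned on $w(u)$ having class $\gamma_e$, beginning with $b$, and ending with $b$ followed by the word of length $|W_\omega|$ and value $z$. By Lemmas \ref{class}(2) and \ref{arcs}, this condition has probability $Q^{-o(1)}$. Put $u_\omega=u+\sum_ih_{i,\omega_i}$. We show that these integers work with probability $1-o(1)$.

Since $u_\omega\equiv u_e\pmod\mm$, it can only fail to be allowed through a prime $\pi\mid d$ with $\pi\nmid\mm$. If $\pi\le Q^{\varepsilon/4}$, Lemma \ref{arcs} with modulus $\mm\pi$ shows that $\pi\mid u_\omega$ has probability at most $2/\pi$. For larger $\pi$ the probability is at most $Q^{o(1)}/\pi$. As $d$ has $O(m/\log m)$ prime factors, these probabilities sum to $o(1)$.

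By Lemma \ref{arcs}, the letters of $w(u)$ on any two consecutive windows are asymptotically uniform. With probability $1-o(1)$, window $1$ of $w(u)$ therefore absorbs a carry of size $R+1$ in each coordinate. Then $[w(u_\omega)]=[w(u)]+\sum_i[w(h_{i,\omega_i})]$, so $w(u_\omega)$ has the required class and shape.

On two consecutive windows, the letters of $w(u_\omega)$ determine those of $w(u)$ up to boundedly many choices of an incoming carry. They therefore have bounded density with respect to uniform letters. Together with (C), this gives typicality. It also shows that, with probability $1-o(1)$, no coordinate of any $M_{i,\omega}$ is identically zero.

Finally, add the term $[w(h_{i,\omega_i})]$ last. It can change windows $i-1$ and $i$ only by a carry that crosses all of window $i+1$, and such a carry would leave a zero coordinate there. For $i\ge R-1$ no carry arises, because none leaves the positions of $W_\omega$. So these windows do not depend on $\omega_i$.
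\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $c_*$ be a term of least valuation among the $c_j\alpha_j^m$. By Lemma \ref{class}(1), some typical word of length $m$ and class $\gamma_e$ has $\ord f\le Cm$. Proposition \ref{normal}(1) then gives $\ord c_*\le(C+o(1))m$. Let $\bar c_j\in\KK$ be the image of $c_j\alpha_j^m/c_*$. These are not all zero. Put $x_1=b^{-1}o\in X$, and define a linear form on $M_{n_*}(\KK)$ by
$$
\tau(B)=\sum_j\bar c_j\Tr\bigl(\text{the diagonal block $(j,x_1)$ of }B\bigr).
$$

Take a configuration and the words of Proposition \ref{grid}. Put
$$
J_{i,\omega}=J(M_{i-1,\omega},M_{i,\omega}),\qquad J_\omega=J_{1,\omega}\cdots J_{R,\omega}.
$$
The matrix $J_{i,\omega}$ does not depend on $\omega_i$. The windows are typical and fill all but $o(m)$ positions, so $\ord\mathcal E(w(u_\omega))\ge(C+c_0-o(1))m$. Divide (\ref{vanish}) by $c_*$, and use (\ref{chain}) and the cyclic invariance of the trace. We obtain
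\begin{equation}\label{zero}
\tau\bigl(J_\omega\,\rho(W_\omega)\bigr)=0\qquad(\omega\in\Lambda).
\end{equation}
The matrix $J_\omega\rho(W_\omega)$ is invertible. It preserves the blocks at $x_1$, since $w(u_\omega)$ fixes $o$. By Proposition \ref{free},
\begin{equation}\label{nonzero}
\sigma\longmapsto\tau\bigl(J_\omega\,\rho(W_\omega)\,\sigma\bigr)\text{ is not identically zero on }N.
\end{equation}

Choose a basis $\Sigma\subset N$ of the linear span of $N$, so that $|\Sigma|\le n_*^2$. Condition (\ref{nonzero}) can be tested on $\Sigma$. Let $\mathcal A$ be the affine space of all families of matrices $(J_{i,\omega})$ with $J_{i,\omega}$ independent of $\omega_i$. It has dimension $n_*^2RL^{R-1}$.

Consider the set of $(g_\omega)\in H$ for which some point of $\mathcal A$ satisfies (\ref{zero}) and (\ref{nonzero}) for every $\omega$, with $g_\omega$ in place of $\rho(W_\omega)$. This set is constructible by Chevalley's theorem. It contains the images of all configurations, so it contains a dense open subset of $H$. Since $\Sigma^\Lambda\subset H$, we can choose $(g_\omega)$ such that $(g_\omega\sigma_\omega)$ belongs to this set for every $(\sigma_\omega)\in\Sigma^\Lambda$.

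Now consider the $|\Sigma|L^R$ polynomials on $\mathcal A$
$$
F_{\omega,\sigma}(J)=\tau(J_\omega g_\omega\sigma)\qquad(\omega\in\Lambda,\ \sigma\in\Sigma),
$$
each of degree at most $R$. For every $(\sigma_\omega)\in\Sigma^\Lambda$ there is a point of $\mathcal A$ at which, for each $\omega$, the polynomial $F_{\omega,\sigma_\omega}$ vanishes and some $F_{\omega,\sigma}$ does not. A given pattern of vanishing and non-vanishing thus accounts for at most $(|\Sigma|-1)^{L^R}$ of the tuples $(\sigma_\omega)$.

By the theorem of R\'onyai, Babai and Ganapathy \cite{RBG}, a family of $a$ polynomials of degree at most $R$ in $t$ variables has at most $\binom{aR+t}{t}\le(aR+1)^t$ such patterns. Hence
$$
|\Sigma|^{L^R}\le(|\Sigma|-1)^{L^R}\,(n_*^2RL^R+1)^{n_*^2RL^{R-1}}.
$$
This contradicts (\ref{L}) and proves Theorem \ref{main}. \qed

\section{Ranks of elliptic curves}\label{elliptic}

We now prove Theorem \ref{ranks}. Let $U\subset\mathbb G_m$ be the locus of good reduction, let $\pi:\mathcal E\to U$ be the smooth model of $E$, and let $\mathcal F=R^1\pi_*\overline\QQ_\ell$ with $\ell\ne p$. Since $E$ is non-isotrivial, $\mathcal F$ is geometrically irreducible. Put
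$$
H_\chi=H^1_c(U_{\bar k},\mathcal F\otimes\mathcal L_\chi),
$$
and let $\mathrm{Fr}$ be the Frobenius of $k_m$ acting on it. The other cohomology groups with compact support vanish. The dimension $n$ of $H_\chi$ does not depend on $\chi$, because $\mathcal L_\chi$ is tame.

For $Y=\mathcal E$ or $Y=U\times\mathbb P^1$, with its map $t$ to $\mathbb G_m$, write $S_Y(\chi)=\sum_{y\in Y(k_m)}\chi(t(y))$. Extend $t$ multiplicatively to symmetric powers. Counting effective zero-cycles gives
$$
\exp\sum_{j\ge1}S_Y(\chi\circ N_{k_{jm}/k_m})\frac{z^j}{j}=\sum_{j\ge0}S_{\mathrm{Sym}^jY}(\chi)\,z^j.
$$
By the trace formula, each $\Tr(\mathrm{Fr}^j|H_\chi)$ therefore belongs to $\RR$. These traces lie in $\QQ(\mu_{Q-1})$ and are unchanged under $\chi\mapsto\chi^p$, so they lie in $\QQ_p$. If $Q\zeta$ is an eigenvalue and $\zeta$ is a root of unity, then $\zeta$ has degree at most $n$ over $\QQ_p$. Hence $\zeta^a=1$ for an integer $a$ depending only on $n$ and $p$. Put
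$$
S(\chi)=\det(Q^a-\mathrm{Fr}^a\mid H_\chi)\in\RR.
$$

The $L$-function of $E$ twisted by $\chi$ is given by Frobenius on a quotient of $H_\chi$. So it is non-zero at $s=1$ whenever $S(\chi)\ne0$. The Kummer sequence embeds $E(\bar k(t^{1/d}))\otimes\overline\QQ_\ell$ in a quotient of $\bigoplus_\chi H_\chi(1)$, and a power of Frobenius acts trivially on the image. Hence
$$
\operatorname{rank}E(\bar k(t^{1/d}))\le n\cdot\#\{\chi\in T_m:S(\chi)=0\}.
$$
By Theorem \ref{main} and Corollary \ref{count}, it remains to show that $S$ has $o(Q)$ zeros.

Let $\mathcal N=j_*\mathcal F(1)[1]$, where $j:U\to\mathbb G_m$ is the inclusion. This is a geometrically irreducible perverse sheaf of weight $0$. Let $G_{\mathrm{geom}}\subset G_{\mathrm{arith}}$ be its Tannakian groups in the sense of \cite{K12}. For all but boundedly many $\chi$, the eigenvalues of $\mathrm{Fr}/Q$ on $H_\chi$ that have modulus $1$ are those of the Frobenius class of $\chi$ in $G_{\mathrm{arith}}$.

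At one of $0,\infty$ the local monodromy of $\mathcal F$ is unipotent, and at the other it has no invariants. By \cite[Theorem 16.1]{K12}, the weight of the determinant of the Frobenius class of the trivial character is the difference between the dimensions of the unipotent parts at $\infty$ and at $0$. Here that is $\pm2$. The determinant is therefore not geometrically of finite order, since otherwise a power of it would be a constant twist of the unit object, of weight $0$.

The group $G_{\mathrm{geom}}$ is irreducible and reductive, so it now contains all scalars. It then has finite index in its normalizer, and hence in $G_{\mathrm{arith}}$. By \cite[Chapter 7]{K12}, as $m$ grows in a residue class modulo this index, the Frobenius classes become equidistributed according to Haar measure on a coset of a maximal compact subgroup of $G_{\mathrm{geom}}$. This measure is invariant under the scalars of modulus $1$. It therefore gives measure zero to the closed set of elements having an $a$-th root of unity as an eigenvalue. So $S$ has $o(Q)$ zeros, and Theorem \ref{ranks} follows. \qed

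\begin{thebibliography}{BKM}
\bibitem[AS]{AS} A. Adolphson and S. Sperber, \emph{Twisted exponential sums and Newton polyhedra}, J. Reine Angew. Math. 443 (1993).
\bibitem[BS]{BS} A. Bah and K. V. Shuddhodan, \emph{Uniform stratified vanishing and equidistribution on $\mathbb G_m^d$}, arXiv:2608.00304.
\bibitem[BKM]{BKM} J. Byszewski, J. Konieczny and C. M\"ullner, \emph{Gowers norms for automatic sequences}, Discrete Anal. (2023).
\bibitem[CH]{CH} A. Chernikov and N. Hempel, \emph{On $n$-dependent groups and fields II}, Forum Math. Sigma 9 (2021).
\bibitem[Dw]{Dw} B. Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. 82 (1960).
\bibitem[FFK]{FFK} A. Forey, J. Fres\'an and E. Kowalski, \emph{Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.
\bibitem[GS]{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
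\bibitem[HK]{HK} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).
\bibitem[K88]{K88} N. M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies 116, 1988.
\bibitem[K12]{K12} N. M. Katz, \emph{Convolution and equidistribution}, Ann. of Math. Studies 180, 2012.
\bibitem[Ki]{Ki} J. F. C. Kingman, \emph{The ergodic theory of subadditive stochastic processes}, J. Roy. Statist. Soc. B 30 (1968).
\bibitem[LZZ]{LZZ} Q. Lu, W. Zheng and Z. Zheng, \emph{On the distribution of Jacobi sums}, arXiv:1305.3405.
\bibitem[RL]{RL} A. Rojas-Le\'on, \emph{Equidistribution and independence of Gauss sums}, arXiv:2207.12439.
\bibitem[RBG]{RBG} L. R\'onyai, L. Babai and M. K. Ganapathy, \emph{On the number of zero-patterns of a sequence of polynomials}, J. Amer. Math. Soc. 14 (2001).
\bibitem[Se]{Se} J.-P. Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).
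\bibitem[Sp]{Sp} L. Spiegelhofer, \emph{The level of distribution of the Thue--Morse sequence}, Compos. Math. 156 (2020).
\bibitem[U07]{U07} D. Ulmer, \emph{Jacobi sums, Fermat Jacobians, and ranks of abelian varieties over towers of function fields}, Math. Res. Lett. 14 (2007).
\bibitem[U14]{U14} D. Ulmer, \emph{Explicit points on the Legendre curve}, J. Number Theory 136 (2014).
\bibitem[Xi]{Xi} P. Xi, \emph{Equidistributions of Jacobi sums}, arXiv:1809.04286.
\bibitem[Y]{Y} K. Yamamoto, \emph{On a conjecture of Hasse concerning multiplicative relations of Gaussian sums}, J. Combin. Theory 1 (1966).
\bibitem[Z]{Z} B. Zurbuchen, \emph{Equidistribution and convolution: arithmetic fiber functors}, arXiv:2602.21878.
\end{thebibliography}

\end{document}
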